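\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}

\title[Shrinkers, cones and expanders]{Shrinkers, cones and expanders at singular times of the K\"ahler--Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every blow-up of the K\"ahler--Ricci flow through a volume-noncollapsing singularity of a polarized projective manifold is self-similar on both sides of the singular time. A shrinking soliton becomes a K\"ahler cone, and the cone evolves as an expanding soliton.
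\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A solution of the K\"ahler--Ricci flow $\partial_t\omega=-\Ric(\omega)$ is \emph{self-similar} about $t=0$ if there are real functions $W_t$ and one holomorphic vector field $\xi$ such that
\begin{equation}\label{eq:ss}
\sqrt{-1}\,\partial\db W_t=\omega(t)+t\Ric(\omega(t)),\qquad \nabla^{1,0}_{\omega(t)}W_t=\xi .
\end{equation}
At $t=-1$ these equations define a gradient shrinking soliton, at $t=0$ a K\"ahler cone, and at $t=1$ a gradient expanding soliton. The maps $D_\lambda=\exp(\log\lambda\cdot\operatorname{Re}\xi)$ satisfy $D_\lambda^*\omega(\lambda t)=\lambda\omega(t)$.

Feldman--Ilmanen--Knopf \cite{FIK} found that a single solution of \eqref{eq:ss} can exist on both sides of $t=0$. Their shrinker on the blow-up of $\mathbb C^n$ contracts to a cone, and the flow continues as one of Cao's expanders \cite{Cao}. Many solitons of each kind are now known. Expanders coming out of smooth cones were constructed and classified by Conlon--Deruelle and Conlon--Deruelle--Sun \cite{CD,CDS}. Sun--Zhang \cite{SZ} showed that shrinkers live on polarized Fano fibrations, and Collins--Huang--Tong--Xu \cite{CHTX} recently constructed one on every smooth toric Fano fibration. Much of the interest in these metrics comes from the expectation that the example of \cite{FIK} is typical of how the flow performs birational surgery.

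Let $X$ be a projective manifold of dimension $n\ge2$. Let $\omega(t)$, $t\in[-T,0)$, be a maximal K\"ahler--Ricci flow whose initial class is $2\pi c_1$ of an ample $\Q$-divisor. We assume throughout that the volume does not tend to zero. The limiting class is then $2\pi c_1(L)$ for a big and semiample $\Q$-divisor $L$. By \cite{BCHM} there are birational morphisms
\[
X\xrightarrow{\ \pi\ }Y\xleftarrow{\ \pi^+\ }X^+=\operatorname{Proj}_Y\bigoplus_{m\ge0}\pi_*\mathcal O_X(mK_X),
\]
where $\pi$ is defined by $L$. Flips and divisorial contractions are the basic cases. Song--Tian \cite{ST} continued the flow on the variety $X^+$, which is usually singular, for $t\in(0,t_0]$. The flow is smooth across $t=0$ on the largest open set $U\subset Y$ over which $\pi$ is an isomorphism. We regard $U$ as a subset of both $X$ and $X^+$. The following picture goes back to \cite{FIK}, and was proposed for general surgeries by Song \cite{Song}.

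\begin{conj}\label{conj}
Parabolic blow-ups of the flow through $t=0$ converge to a shrinking soliton for $t<0$ and to an expanding soliton for $t>0$. The two solitons meet at $t=0$ in a common asymptotic cone.
\end{conj}

The half $t<0$ has recently been settled. Jian--Song \cite{JS1,JS2} proved that the scalar curvature is of Type I. Using Bamler's theory \cite{Bam1,Bam2,Bam3}, they deduced that blow-ups at a point of $X$ converge to possibly singular shrinkers $Z$. Hallgren--Zhang \cite{HZ} showed that each such $Z$ is a polarized Fano fibration $\pi_0:Z\to Y_0$ over an affine cone. Li--Zhang \cite{LZ} determined the cone at infinity of smooth shrinkers.

Much less is known for $t>0$. Metric flips with symmetry were constructed in \cite{SY,Song}, and flows modelled on a prescribed smooth expander in \cite{GS}. The work closest in aim to ours is that of Chen--Hallgren--Lavoyer \cite{CHL} on tangent flows in the analytic minimal model program, which predates the general estimate of \cite{JS1}.

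We prove the other half of Conjecture~\ref{conj} in every dimension, with no assumption on the curvature, the contraction or the shrinker.

\begin{thm}\label{thm:main}
Let $x\in X$ and $\tau_i\to0^+$, and put $\omega_i(t)=\tau_i^{-1}\omega(\tau_it)$. Pass to a subsequence converging for $t<0$ to a shrinker $\pi_0:Z\to Y_0$ with soliton field $\xi$. Then $\pi_0$ is birational. Let $Z^\circ$ be the Zariski open set of smooth points of $Z$ at which $\pi_0$ is an isomorphism. Along a further subsequence the following hold.
\begin{enumerate}
\item There are embeddings $\Phi_i$ of an exhaustion of $Z^\circ$ into $U$ such that $\Phi_i^*\omega_i(t)$ converges smoothly on compact subsets of $Z^\circ\times\R$ to a K\"ahler--Ricci flow $\omega_\infty(t)$.
\item The limit satisfies \eqref{eq:ss} for every $t\in\R$. Thus $\omega_\infty(0)$ is a K\"ahler cone, and $\omega_\infty(t)$, $t>0$, is a gradient expanding soliton coming out of it, with the same vector field as the shrinker.
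\item For each $t>0$ and $z\in Z^\circ$, the completions of $(X^+_{\rm reg},\omega_i(t),\Phi_i(z))$ converge in the pointed Gromov--Hausdorff sense to the completion of $(Z^\circ,\omega_\infty(t),z)$.
\end{enumerate}
Both solitons have bounded nonnegative scalar curvature, and $\Vol B(z,r)\sim r^{2n}$ for $r\gg1$.
\end{thm}

By (3), no part of the blow-up is lost by working on $Z^\circ$. The proof also shows that the flow leaves the singularity at the Type I rate. This is the counterpart after the surgery of the estimates in \cite{JS1,JS2}.

\begin{thm}\label{thm:typeI}
There are $C,\kappa>0$ such that, for all small $t>0$, on $(X^+_{\rm reg},\omega(t))$ we have
\[
|R|\le\frac Ct,\qquad \Vol B(y,r)\ge\kappa r^{2n}\quad\text{for all }y\text{ and all }r\le\sqrt t .
\]
Moreover, each fibre of $\pi^+$ has a neighbourhood whose smooth points form a set of diameter at most $C\sqrt t$.
\end{thm}

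These results concern the first singular time. We obtain the completed expander as a metric space. We do not prove that it is an algebraic variety, or that it is determined by the cone.

There are two main difficulties.
\begin{itemize}
\item For $t>0$ the flow lives on an incomplete manifold with no curvature bound. The theorems of Perelman and Bamler do not apply to it directly.
\item The limit on $Z^\circ$ is also incomplete. It is conical at $t=0$, but there is no uniqueness theorem to carry self-similarity forward in time.
\end{itemize}

Our strategy is the following. The K\"ahler potential depends concavely on time and on the initial data. We use this to bound the gradient and the Laplacian of solutions of the heat equation on $X^+$. A partial $C^0$ estimate at $t=0$ provides Fubini--Study metrics on $Y$ at every scale, and the Schwarz lemma carries them across the singular time. This gives the scalar curvature bound. Noncollapsing follows from a dual form of Perelman's monotonicity formula, which involves only the forward heat equation.

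On the limit, the failure of \eqref{eq:ss} is measured by a complex solution $H$ of the heat equation that vanishes for $t\le0$. Since the volume form decreases in time, $H$ and $\db H$ are square integrable. The key step is to show that $\partial H$ is square integrable as well. This can fail on an incomplete K\"ahler manifold, and we deduce it from the gradient estimate on $X^+$. An energy argument then gives $H=0$.

Section~\ref{sec:back} collects the known results that we use. Section~\ref{sec:heat} treats the heat equation on $X^+$. Section~\ref{sec:C0} proves the partial $C^0$ estimate, and Sections~\ref{sec:scal} and~\ref{sec:ent} prove Theorem~\ref{thm:typeI}. Section~\ref{sec:limit} constructs the limit flow, and Section~\ref{sec:ss} completes the proof of Theorem~\ref{thm:main}.

\section{Background}\label{sec:back}

\subsection{Conventions}
We write $dd^c=\sqrt{-1}\,\partial\db$, $dV=\omega^n$ and $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\Rc$, the operator $\Delta=\tr_\omega dd^c$ is the Laplace--Beltrami operator, and $|\nabla w|=|\db w|$ for real $w$. Put $\square=\partial_t-\Delta$. We have $\square R=|\Ric|^2$. If $\square w=0$, then
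\begin{equation}\label{eq:bochner}
\square|\nabla w|^2=-|\nabla^{1,0}\partial w|^2-|dd^cw|^2=-2|\nabla^2w|^2,\qquad \square|\db w|\le0 .
\end{equation}
The identity is for real $w$. The inequality follows from Kato's inequality and holds for complex $w$.

A \emph{weight} on a real line bundle is the collection of local potentials $\vphi$ of a Hermitian metric $e^{-\vphi}$. The logarithm of a volume form is a weight on the canonical bundle $K$. We write $\omega(t)=dd^c\vphi_t$, where $\vphi_t$ is a weight on $L+tK$ with $\dot\vphi=\log\omega^n$. Then $\ddot\vphi=-R$, and $W_t=\vphi_t-t\dot\vphi_t$ is a weight on $L$ with
\begin{equation}\label{eq:W}
dd^cW=\omega+t\Ric,\qquad \partial_tW=tR .
\end{equation}

Let $\vartheta=k^{-1}\log\sum|\sigma_a|^2$, where the $\sigma_a$ are sections of $kL$ with no common zero. Put $\theta=dd^c\vartheta$ and $\tr\theta=\tr_\omega\theta$. By \eqref{eq:W} and the parabolic Schwarz lemma,
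\begin{equation}\label{eq:schwarz}
\square(W-\vartheta)=\tr\theta-n,\qquad
\square\tr\theta\le C_nk(\tr\theta)^2-\frac{|\nabla\tr\theta|^2}{\tr\theta}.
\end{equation}
In particular
\begin{equation}\label{eq:schwarz2}
\square\big(\log(1+\tr\theta)-C_nk(W-\vartheta+nt)\big)\le0 .
\end{equation}

\subsection{The Flow Through the Singular Time}
Put $M=X^+_{\rm reg}$. Fix a Fubini--Study weight $\vartheta_Y$ on $L$, a Fubini--Study form $\theta^+$ on $X^+$, and smooth weights $\log\Omega$ on $K_X$ and $\log\Omega^+$ on $K_{X^+}$. Let $\psi\le0$ be the logarithm of the sum of the squared norms of a set of generators of the ideal of $X^+_{\rm sing}$. We decrease $t_0$ when convenient.

\begin{prop}[Song--Tian \cite{ST}; see also \cite{BG}]\label{prop:ST}
The flow has the following properties.
\begin{enumerate}
\item It is smooth on $U\times[-T,t_0]$ and on $M\times(0,t_0]$. The function $\vphi_t-\vartheta_Y-t\log\Omega$ is uniformly bounded for $t<0$, and $\vphi_t-\vartheta_Y-t\log\Omega^+$ is uniformly bounded for $t>0$.
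\item On compact subintervals of $(0,t_0]$ we have
\[
|\dot\vphi-\log\Omega^+|\le C,\qquad R\ge-C,\qquad \omega\ge C^{-1}e^{C\psi}\theta^+ .
\]
\item Let $s>0$ and $h\in C_c^\infty(M,\R)$. For small $|\eps|$ there is a smooth solution $\vphi^\eps$ on $M\times[s,t_0]$ with $\vphi^\eps_s=\vphi_s+\eps h$ and $\vphi^\eps-\vphi$ bounded. It satisfies {\rm(2)} and local $C^\infty$ bounds, uniformly in $\eps$. For some $C$ independent of $y\in M$, the function $(t,\eps)\mapsto\vphi^\eps_t(y)-C(t^2+\eps^2)$ is concave.
\end{enumerate}
\end{prop}

In \cite{ST} the map $\pi$ contracts one extremal ray, but the estimates use only that $L$ and $K_{X^+}$ are $\Q$-Cartier. The solution is a limit of smooth Monge--Amp\`ere flows on a resolution, whose reference forms are affine in $t$. These satisfy $\square\ddot\vphi\le-\ddot\vphi^2/n$, which gives the lower bound for $R$.

For (3), restart these smooth flows at time $s$ after adding $\eps h$. The a priori estimates are unchanged, because $h$ has compact support in $M$. The second derivative in any direction of the $(t,\eps)$-plane is a subsolution of the heat equation and is bounded above at $t=s$. This gives the concavity; compare \cite{GLZ}.

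\subsection{The Flow Before the Singular Time}
Let $\cN_x(\tau)$ be the Nash entropy of a conjugate heat kernel based at $(x,0)$. It is nonincreasing in $\tau$ and uniformly bounded. The heat kernel of $X$ between times $s<t<0$ is at most $C(t-s)^{-n}$; see \cite{Bam1}.

\begin{thm}[Bamler, Jian--Song, Hallgren--Zhang]\label{thm:known}
We have $|R|\le C/|t|$ on $X\times[-T,0)$.

Suppose that $x_i\in X$, $\tau_i\to0$, and $\cN_{x_i}(\tau_i/A)-\cN_{x_i}(A\tau_i)\to0$ for every $A$. Then the following hold along a subsequence.
\begin{enumerate}
\item There are a connected complex manifold $\cR$ and embeddings $\Phi_i$ of an exhaustion of $\cR$ into $X$, such that $\Phi_i^*J$ and $\Phi_i^*\omega_i(t)$ converge locally smoothly on $\cR\times(-\infty,0)$. The limit satisfies \eqref{eq:ss}, with $\operatorname{Re}\xi$ complete, $\partial_tW=tR$ and $|\nabla W|^2=W-t^2R$.
\item Let $(Z,d)$ be the completion of $\cR$ at time $-1$. For $t<0$, the spaces $(X,g_i(t),x_i)$ converge in the pointed measured Gromov--Hausdorff sense to $(Z,\sqrt{|t|}\,d,z_t)$. The convergence is compatible with $\Phi_i$ and $D_\lambda$, and the points $z_t$ stay in a bounded set.
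\item The set $Z\setminus\cR$ has Minkowski codimension at least four. For $f=W_{-1}\ge0$, the function $1+f$ is comparable to $1+d(z_{-1},\cdot)^2$, and $\Vol\{f\le A\}\le CA^n$ for $A\ge1$.
\end{enumerate}
The hypothesis holds if $x_i=x$ is fixed. In that case $Z$ is a klt variety with smooth locus $\cR$. There is then a projective morphism $\pi_0:Z\to Y_0$ with connected fibres onto a normal affine cone, and $-K_Z$ is relatively ample. The field $\xi$ generates a torus action for which $\pi_0$ is equivariant.
\end{thm}

The first assertion is \cite[Theorem 1.1]{JS1}. For a fixed point the rest is \cite[Theorem 1.3 and Lemma 4.1]{JS2} and \cite[Theorem A]{HZ}. For moving points the entropy hypothesis makes the limit a soliton by \cite[Theorem 2.18]{Bam2}, and (1)--(3) follow from \cite{Bam2,Bam3,HJ} in the same way. By \eqref{eq:W}, the Type I bound gives
\begin{equation}\label{eq:Wlip}
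|W_t-W_0|\le C|t|\qquad\text{on }X\times[-T,0).
\end{equation}

\section{The Heat Equation After the Surgery}\label{sec:heat}

Let $\eta_j=\chi(\psi/j)$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on $(-\infty,-2]$, and $\chi=1$ on $[-1,0]$. The next lemma applies equally to the flows $\vphi^\eps$.

\begin{lem}\label{lem:max}
On a compact subinterval of $(0,t_0]$, the norms $j\|\Delta\eta_j\|_{L^1}$ and $\|\nabla\eta_j\|_{L^2}$ are bounded, and they tend to zero at each time. Suppose that $Q\le C(1-\psi)$ is continuous on $M\times[s,t]$ and that $\square Q\le0$ where $Q>0$. If $R\ge-C_0$, then
\[
\int_M Q_+(t)\,dV_t\le e^{C_0(t-s)}\int_M Q_+(s)\,dV_s .
\]
\end{lem}

\begin{proof}
On a log resolution, $dd^c\psi$ is the sum of a smooth form and the current of integration along a divisor. The divisor is exceptional, since $X^+$ is normal. Hence its intersection with $(L+tK_{X^+})^{n-1}$ vanishes. As $\omega(t)$ has bounded potentials, it follows that
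\[
\int_M|\Delta\psi|\,dV\le C,\qquad \int_M\Delta\psi\,dV=0 .
\]
Choose a nondecreasing $\tilde\chi$ which vanishes on $(-\infty,-3]$, is constant near $0$, and has $\tilde\chi'\ge1$ on $[-2,-1]$. Then
\[
\frac1j\int_{\{-2j\le\psi\le-j\}}|\nabla\psi|^2\,dV\le-\int_M\tilde\chi(\psi/j)\Delta\psi\,dV\longrightarrow0 .
\]
This proves the first assertion. For the second, we have
\[
\frac{d}{dt}\int Q_+\eta_j\,dV\le C_0\int Q_+\eta_j\,dV+Cj\|\Delta\eta_j\|_{L^1},
\]
and we let $j\to\infty$.
\end{proof}

Let $P_{s,t}$ be the limit of the Dirichlet heat flows on an exhaustion of $M$. By Lemma~\ref{lem:max}, $P_{s,t}h$ is the only bounded solution with initial value $h$. In particular $P_{s,t}1=1$.

For smooth $G\ge0$ put $\cG G(t)=\int_s^tP_{r,t}G(r)\,dr$. This is the least nonnegative solution of $\square z=G$. If it is finite at one point, then it is smooth at all earlier times, by the local Harnack inequality. If $Q\ge0$ is bounded and $\square Q\le B-G$ for a constant $B\geq0$, then
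\begin{equation}\label{eq:green}
\cG G\le\sup Q+B(t-s),\qquad \int_s^t\!\!\int_MG\,dV\,dr\le C(\sup Q+B).
\end{equation}
The first bound follows from minimality, and the second by integrating against $\eta_j$.

\begin{lem}\label{lem:Rlower}
There is $C_0$ such that $R\ge-C_0$ on $U\times[-T,t_0]$. Hence $dV_t\le e^{C_0(t-s)}dV_s$ on $U$ for $s\le t$.
\end{lem}

\begin{proof}
It suffices to work on a short interval $[-\kappa,\kappa]$. For small $\delta$ put $D=\vphi_{t+\delta}+\vphi_{t-\delta}-2\vphi_t$. Concavity of $\log\det$ gives $\square D\le0$, and $D\le C\delta^2$ at $t=-\kappa$. By Proposition~\ref{prop:ST}(1),
\[
\vphi_t=\vartheta_Y+t\log\Omega+\max(t,0)\log(\Omega^+/\Omega)+O(1).
\]
The definition of $X^+$ gives $\Omega^+\le C\Omega$. Thus $D$ is bounded above.

Take a common resolution of $X$ and $X^+$ that is an isomorphism over $U$, with a K\"ahler form $\tilde\theta$. Choose $\psi_Y\le0$ with logarithmic poles exactly along the complement of $U$, and with $dd^c(\vartheta_Y+\psi_Y)\ge2c\tilde\theta$. Put $\Psi=\vartheta_Y+t\log\Omega+\psi_Y-\vphi_t$. If $\kappa$ is small, then $\Psi\le\psi_Y/2+C$ and
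\[
\square\Psi\le\log(\Omega/\omega^n)+n-c\tr\tilde\theta\le C .
\]
Apply the maximum principle to $D+\eps(\Psi-Ct)$ and let $\eps\to0$. This gives $D\le C\delta^2$, and we let $\delta\to0$.
\end{proof}

For a holomorphic function, the logarithm of the gradient is a subsolution of logarithmic growth. This was used in \cite{CCHSTT} to study singular K\"ahler--Einstein metrics. For a general solution $w$ there is an error term $|dd^cw|^2$. We control it by the second variation of the flow.

\begin{prop}\label{prop:grad}
Let $0<s<t<t_0$. If $h$ is a complex Lipschitz function with compact support in $M$, then
\begin{equation}\label{eq:grad}
|\db P_{s,t}h|\le P_{s,t}|\db h| .
\end{equation}
If $h$ is real, bounded and continuous, then $|\nabla P_{s,t}h|^2\le\sup h^2/(2(t-s))$.
\end{prop}

\begin{proof}
It is enough to show that $\nabla P_{s,t}h$ is bounded when $h\in C_c^\infty(M,\R)$. Both estimates then follow from Lemma~\ref{lem:max}, applied with the subsolutions $|\db w|$ and $2(t-s)|\nabla w|^2+w^2$, and approximation.

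\textbf{Step 1: The second variation.} Let $\vphi^\eps$ be as in Proposition~\ref{prop:ST}(3), with heat operator $\square_\eps$. The difference $\vphi^{\eps+\delta}-\vphi^\eps$ is a bounded subsolution for $\square_\eps$, so $|\vphi^{\eps+\delta}-\vphi^\eps|\le|\delta|\sup|h|$. By local Schauder estimates and uniqueness of bounded solutions, the difference quotients converge locally smoothly to $w^\eps=P^\eps_{s,t}h$.

Put $B_\delta=dd^c(\vphi^{\eps+\delta}-\vphi^\eps)$ and
\begin{equation}\label{eq:z}
z^\eps_\delta=2\delta^{-2}\big(\vphi^\eps+\delta w^\eps-\vphi^{\eps+\delta}\big).
\end{equation}
This function is bounded and vanishes at time $s$. It satisfies
\[
\square_\eps z^\eps_\delta=2\delta^{-2}\big(\tr B_\delta-\log\det(1+B_\delta)\big)\ge0,
\]
and the right side tends to $|dd^cw^\eps|^2$ locally uniformly as $\delta\to0$. Hence $z^\eps_\delta\ge0$, and by Fatou's lemma
\begin{equation}\label{eq:fatou}
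\cG^\eps|dd^cw^\eps|^2\le\liminf_{\delta\to0}z^\eps_\delta .
\end{equation}
Fix $y\in M$. The concave function $\eps\mapsto\vphi^\eps_{t_0}(y)$ is twice differentiable almost everywhere. So for almost every $\eps$, the left side of \eqref{eq:fatou} is finite on $M\times[s,t_0)$.

\textbf{Step 2: The logarithm of the gradient.} Fix such an $\eps$ and omit it from the notation. Put $p=|\nabla w|^2$. The cutoff $\zeta=\chi(\psi+j)$ has $|\nabla\zeta|^2+|\Delta\zeta|\le Ce^{Cj}$. By \eqref{eq:bochner}, $\zeta^2p+C'e^{Cj}w^2$ is a bounded subsolution. Therefore $p\le Ce^{-C\psi}$.

For $N\ge1$ put $Q_N=N\log(1+p/N)$ and $\lambda=p/(N+p)$. Write $a=|\nabla^{1,0}\partial w|$ and $b=|dd^cw|$. Since $|\nabla p|^2\le p(a+b)^2$,
\[
\square Q_N\le(1-\lambda)\big(\lambda(a+b)^2-a^2-b^2\big)\le(2\lambda-1)b^2\le\lambda b^2 .
\]
The middle inequality comes from maximizing over $a$. As $Q_N\le C_N(1-\psi)$, Lemma~\ref{lem:max} gives
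\[
Q_N\le\sup|\nabla h|^2+\cG(\lambda b^2).
\]
The last term tends to zero as $N\to\infty$, by Step 1 and dominated convergence. Thus $|\nabla w^\eps|\le C$ for almost every $\eps$, with $C$ independent of $\eps$. By continuity the bound holds for every $\eps$.
\end{proof}

We will use the following integration by parts twice. Suppose that $\omega$ and $w$ depend on a parameter $a$. Since $\Delta\eta_j\,dV=n\,dd^c\eta_j\wedge\omega^{n-1}$ and $\partial_a\omega$ is closed,
\begin{equation}\label{eq:flux}
\Big|\int_M\partial_aw\,\Delta\eta_j\,dV-\partial_a\int_Mw\,\Delta\eta_j\,dV\Big|
\le C_n\|\nabla w\|_{L^\infty}\|\nabla\eta_j\|_{L^2}\|\partial_a\omega\|_{L^2}.
\end{equation}

\section{The Partial $C^0$ Estimate at the Singular Time}\label{sec:C0}

Let $k$ be a large integer with $kL$ Cartier, and put $\tau=1/k$. At time $t$ we give $kL$ the metric $e^{-kW_t}$. Let $\|\cdot\|$ be the $L^2$ norm on $X$ at time $-\tau$. At that time $\Ric+k\,dd^cW=k\omega$, so H\"ormander's estimate holds with constant $\tau$. For an orthonormal basis $\sigma_a$ of $H^0(X,kL)$ put
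\[
\rho_k=\tau^n\sum|\sigma_a|^2e^{-kW_{-\tau}},\qquad \vartheta_k=W_{-\tau}+\tau\log\rho_k,\qquad\theta_k=dd^c\vartheta_k .
\]
The weight $\vartheta_k$ is pulled back from $Y$, so it is also defined on $X^+$.

\begin{lem}\label{lem:sections}
At time $-\tau$, every $\sigma\in H^0(X,kL)$ satisfies $|\sigma|^2+\tau|\nabla\sigma|^2\le C\tau^{-n}\|\sigma\|^2$.
\end{lem}

\begin{proof}
By \eqref{eq:W}, the metric on $kL$ evolves by $\partial_tW=\tr dd^cW-n$. The Bochner formula then gives
\[
\square|\sigma|^2=-|\nabla\sigma|^2+nk|\sigma|^2,\qquad \square|\nabla\sigma|\le C(k+|\Ric|)|\nabla\sigma|
\]
on $[-3\tau,-\tau]$. In the second formula, the terms containing $\nabla R$ cancel against the time derivative of the connection. The $L^2$ norms at these times are comparable, since $|R|\le Ck$. The heat kernel bound gives $|\sigma|\le m:=C\tau^{-n/2}\|\sigma\|$ on $[-2\tau,-\tau]$.

For $-2\tau\le s<t\le-\tau$, the equations for $|\sigma|^2$ and $R$ give
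\[
\int_s^tP_{r,t}|\nabla\sigma|^2\,dr\le Cm^2,\qquad \int_s^tP_{r,t}|\Ric|^2\,dr\le Ck .
\]
Let $S$ be the supremum of $(t+2\tau)^{1/2}|\nabla\sigma|$ over $X\times[-2\tau,-\tau]$. Apply Duhamel's formula to $|\nabla\sigma|$ from time $s$, and average over those $s$ for which $(t-s)/(t+2\tau)\in[\delta/2,\delta]$. By Cauchy--Schwarz,
\[
S\le C\delta^{-1/2}m+C\delta^{1/2}S .
\]
Taking $\delta$ small proves the lemma.
\end{proof}

The next proof follows the peak section method of Donaldson--Sun \cite{DS}, with shrinkers in place of cones. Local estimates of this kind along the flow appear in \cite{JST,JS2}.

\begin{prop}\label{prop:C0}
There are $k_0\in\mathbb N$ and $c>0$ such that $\rho_k\ge c$ on $X$ for all large multiples $k$ of $k_0$.
\end{prop}

\begin{proof}
We claim that there are $\delta,c>0$ and $j_0\in\mathbb N$ with the following property. If $k\ge\delta^{-2}$ and $\cN_x(\delta/k)-\cN_x(1/(\delta k))\le\delta$, then $\rho_{jk}(x)\ge c$ for some $j\le j_0$.

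Otherwise there are sequences $x_i$ and $\tau_i=1/k_i$ satisfying the hypothesis of Theorem~\ref{thm:known}, with $\rho_{jk_i}(x_i)\to0$ for every $j$. The curvature of $\Phi_i^*(k_iL)$ at time $-\tau_i$ converges to $dd^cf$. So these bundles subconverge to a flat unitary bundle $\Lambda$ on $\cR$, with its metric multiplied by $e^{-f}$. Consider the bundles $jk_iL$ at time $-\tau_i/j$, with the metrics rescaled accordingly. By self-similarity they converge to $(\Lambda^j,e^{-f})$ over the same shrinker. Here we use that $D_\lambda$ is isotopic to the identity.

Choose a finite set $E\subset\cR$ that is $\eps$-dense in a ball containing all the points $z_t$. Next choose $\eta\in C_c^\infty(\cR)$, equal to $1$ on a fixed neighbourhood of $E$, with $\int|\nabla\eta|^2e^{-f}dV$ small. By Dirichlet's approximation theorem, some power $\Lambda^j$ has an almost parallel unit section on the support of $\eta$. Multiply it by $\eta$, transplant it to $X$, and correct it by H\"ormander's estimate.

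This gives holomorphic sections of $jk_iL$ with bounded rescaled $L^2$ norm. On the image of $E$ their squared norm is at least $\frac12e^{-f}$. These bounds do not depend on $\eps$. For small $\eps$, Lemma~\ref{lem:sections} bounds the sections from below at $x_i$. This contradiction proves the claim.

Since $\cN_x$ is monotone and bounded, for every $x$ and every large $k$ some bounded multiple of $k$ satisfies the hypothesis of the claim. Taking powers of sections, and using Lemma~\ref{lem:sections} and \eqref{eq:Wlip}, we also have $\rho_{jk}\ge c_j\rho_k^j$. A common multiple gives the proposition.
\end{proof}

\begin{prop}\label{prop:cross}
There are $c_0\in(0,1)$ and $C$ such that, for all large multiples $k=1/\tau$ of $k_0$,
\[
\tr\theta_k\le C,\qquad |W-\vartheta_k|\le C\tau\qquad\text{on }U\times[-\tau,c_0\tau].
\]
\end{prop}

\begin{proof}
Put $w=W-\vartheta_k$. Lemma~\ref{lem:sections}, Proposition~\ref{prop:C0} and \eqref{eq:Wlip} give $|w|\le C\tau$ on $[-\tau,0]$, and $\tr\theta_k\le C$ at time $-\tau$. By \eqref{eq:schwarz2}, $\tr\theta_k\le C_1$ on $[-\tau,0]$.

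For $t>0$ we first prove bounds that may depend on $k$. Lemma~\ref{lem:Rlower} gives $w_t\ge w_0-C$, and also $\dot\vphi_t\ge\dot\vphi_{t_0}-C\ge\log\Omega^+-C$. Hence $w$ is bounded on $M\times(0,t_0]$.

Let $Q$ be the subsolution in \eqref{eq:schwarz2}, minus a constant chosen so that $Q\le0$ at $t=0$. The integrals $\int e^Q\,dV_s$ are bounded, since $\int\tr\theta_k\,dV_s$ is an intersection number. Also $Q_+(s)\to0$ locally uniformly on $U$, and $dV_s\le C\Omega$. So $\int Q_+(s)\,dV_s\to0$ as $s\downarrow0$. Lemma~\ref{lem:max} now gives $Q\le0$. Thus $\tr\theta_k$ is bounded on $M\times(0,t_0]$.

The same reasoning shows that the maximum principle holds from $t=0$ for bounded functions. By \eqref{eq:schwarz} we may therefore compare $\tr\theta_k$ with the solution of $y'=C_nky^2$, $y(0)=C_1$. This gives $\tr\theta_k\le2C_1$ for $t\le c_0\tau$. Then $|\square w|\le C$, and so $|w|\le C\tau$.
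\end{proof}

\section{The Scalar Curvature Estimate}\label{sec:scal}

On a compact manifold, the bounds of Proposition~\ref{prop:cross} would control $R$ by the maximum principle, as in \cite{Zh}. On $M$ we must also show that no scalar curvature enters from the singular set.

\begin{prop}\label{prop:scal}
We have $R\le C/t$ on $M$ for all small $t>0$.
\end{prop}

\begin{proof}
Choose a multiple $k=1/\tau$ of $k_0$ with $c_0\tau/2\le t\le c_0\tau$. Put $w=W-\vartheta_k$ and $s=t/2$. We have $|w|\le C\tau$ and $|\square w|\le C$. So Duhamel's formula from time $t/4$ and Proposition~\ref{prop:grad} give $|\nabla w|^2\le C\tau$ on $[s,t]$. By \eqref{eq:bochner} and \eqref{eq:schwarz},
\[
\square\big(|\nabla w|^2+\tau\tr\theta_k\big)\le C-|dd^cw|^2 .
\]
At time $r$ we have $dd^cw=\omega+r\Ric-\theta_k$. So \eqref{eq:green} gives
\[
\cG|\Ric|^2\le C/\tau,\qquad \Ric\in L^2(M\times[s,t]).
\]

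Put $z=(r-s)(R+C_0)\ge0$. Then $\square z=R+C_0+(r-s)|\Ric|^2$, and Cauchy--Schwarz gives $\cG(\square z)\le C$. The function $S=z-\cG(\square z)$ is a nonnegative solution of the heat equation with zero initial value. Hence
\begin{equation}\label{eq:S}
e^{-C_0t}\int_MS(t)\,\eta_j\,dV_t\le\int_s^te^{-C_0r}\int_MS\,\Delta\eta_j\,dV_r\,dr .
\end{equation}
By \eqref{eq:W}, $S$ differs from $(1-s/r)\partial_rw$ by a bounded function. Apply \eqref{eq:flux} with $a=r$ and integrate by parts in $r$. By Lemma~\ref{lem:max}, the right side of \eqref{eq:S} tends to zero as $j\to\infty$. Thus $S(t)=0$, and $z(t)\le C$.
\end{proof}

\section{Entropy and Noncollapsing}\label{sec:ent}

\begin{lem}\label{lem:lap}
If $h\in C_c^\infty(M,\R)$, then $\Delta P_{s,t}h$ is bounded on $M\times[s,t_1]$ for $0<s<t_1<t_0$.
\end{lem}

\begin{proof}
We use the notation of the proof of Proposition~\ref{prop:grad}. Since $|\nabla w^\eps|\le C$, \eqref{eq:bochner} and \eqref{eq:green} bound both $\tilde z^\eps=\cG^\eps|dd^cw^\eps|^2$ and the space-time $L^2$ norm of $\partial_\eps\omega^\eps=dd^cw^\eps$. These bounds are uniform in $\eps$.

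Put $S=z^\eps_\delta-\tilde z^\eps$. As $\delta\to0$, we have $\square_\eps S\to0$ locally uniformly. By \eqref{eq:fatou}, the negative part of $S$ is bounded and tends to zero. So for fixed $j$, inequality \eqref{eq:S} holds for $S$ up to an error that tends to zero with $\delta$.

Integrate this inequality against a test function $b(\eps)\ge0$. The function $-z^\eps_\delta$ is the $\eps$-derivative of a local average of $w^\eps$. So we may integrate by parts in $\eps$ and let $\delta\to0$. By \eqref{eq:flux} with $a=\eps$, the resulting right side tends to zero as $j\to\infty$. It follows that the nonnegative distribution $-\partial_\eps^2\vphi^\eps-\tilde z^\eps$ vanishes. Thus $\partial_\eps^2\vphi^\eps\ge-C$.

We also have $\ddot\vphi\ge-C$ on $[s,t_1]$, by Proposition~\ref{prop:scal}. These two bounds and the joint concavity in Proposition~\ref{prop:ST}(3) give, for $w=w^0$,
\[
\eps w_{t+a}-C(a^2+\eps^2)\le\vphi^\eps_{t+a}-\vphi_t-a\dot\vphi_t\le\eps w_t+C(a^2+\eps^2).
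\]
Taking $\eps=\pm a$ shows that $|\Delta w|=|\partial_tw|\le C$.
\end{proof}

We now carry Perelman's logarithmic Sobolev inequality \cite{Per} across the surgery. Identity \eqref{eq:dual} below is a dual form of his monotonicity formula; see \cite{Lott,BZ} for related computations.

\begin{prop}\label{prop:logsob}
For $0<t<t_0$, $0<a\le1$, and $v\in C_c^\infty(M)$ with $\int v^2\,dV_t=1$,
\[
\int v^2\log v^2\,dV_t\le a\int\big(4|\nabla v|^2+Rv^2\big)\,dV_t-n\log a+C .
\]
\end{prop}

\begin{proof}
For $0<r\le t$ let $u_r\,dV_r=P_{r,t}^*(v^2dV_t)$. By Lemma~\ref{lem:Rlower} the densities $u_r$ are uniformly bounded. So they converge smoothly on $U$ to a probability density $u_0$. For $r<0$ put $u_r\,dV_r=P_{r,0}^*(u_0\,dV_0)$. Here $P_{r,0}h$ is the limit on $U$ of the heat flow of $h$ on $X$. These densities are again bounded. Put
\[
\tau=a+t-r,\qquad F(r)=\int\Big(\frac{|\nabla u|^2}{u}+Ru\Big)dV_r,\qquad N(r)=\int u\log u\,dV_r .
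\]
Integrating against $\eta_j$ gives $N'=F$ for $r\ne0$. At $r=0$ the function $N$ is continuous from the right. It is lower semicontinuous from the left, since $u_r\to u_0$ weakly. Thus $N$ has no upward jump.

We claim that $\tau^2F+nr$ is nondecreasing on $[-T,t]$. If $\square w=0$, then $E=\tau^2R-2\tau\Delta w-|\nabla w|^2$ satisfies
\begin{equation}\label{eq:dual}
\square E=2\big|\tau\Rc-\nabla^2w-\tfrac12g\big|^2-n\ge-n .
\end{equation}
If $\nabla w$ is bounded and $E$ is bounded below, then integration by parts with cutoffs gives
\begin{equation}\label{eq:EF}
\int Eu\,dV_r\le\tau^2F(r).
\end{equation}
This holds also on $U$ at $r=0$, where the cutoffs exist because $\omega(0)$ has bounded potentials. Moreover $\tau^2F(r)$ is the supremum of the left side over smooth compactly supported $w$. To see this, take $w=\tau\eta_j^2\log(u+\eps)$, with no cutoff if $r<0$.

Let $0<r<r'\le t$, and let $w$ be the heat flow of a test function from time $r$. By Propositions~\ref{prop:grad} and~\ref{prop:scal} and Lemma~\ref{lem:lap}, $E$ is bounded. Hence \eqref{eq:dual} gives
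\[
E(r')\ge P_{r,r'}E(r)-n(r'-r).
\]
The same inequality holds for $r<r'\le0$, by the maximum principle on $X$. Integrate it against $u_{r'}\,dV_{r'}$, apply \eqref{eq:EF}, and take the supremum over the test function. This proves the claim on $(0,t]$ and on $[-T,0]$. Finally, $F(0)\le\liminf_{r\downarrow0}F(r)$ by Fatou's lemma and Lemma~\ref{lem:Rlower}. The claim follows.

Consequently $\tau F-N-n\log\tau$ is nondecreasing in $r$. At $r=-T$ it is bounded below, by the logarithmic Sobolev inequality on the compact manifold $X$. Its value at $r=t$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeI}]
The bound on $R$ is Lemma~\ref{lem:Rlower} and Proposition~\ref{prop:scal}. The cutoffs $\eta_j$ extend Proposition~\ref{prop:logsob} to bounded Lipschitz functions. Perelman's argument \cite{Per} then gives the volume bound. It also holds on $X$ for $t<0$ and $r\le\sqrt{|t|}$.

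Let $k=1/\tau$ be as in Proposition~\ref{prop:cross}. Suppose that $t\in[-\tau,c_0\tau]$ and $|t|\ge\eps\tau$. For $y\in Y$, let $\sigma_y$ be a unit section orthogonal to all sections vanishing at $y$. The function $b_y=|\sigma_y|^2/\sum|\sigma_a|^2$ equals $1$ at $y$. Its gradient with respect to $\theta_k$, and hence to $g(t)$, is at most $C/\sqrt\tau$. By Proposition~\ref{prop:C0} and Lemma~\ref{lem:Rlower},
\[
\int_U b_y\,dV_t\le C\tau^n .
\]
So the volume bound limits the number of disjoint balls of radius $c_\eps\sqrt\tau$ with centres in $\{b_y\ge1/2\}$. Every connected subset of $U\cap\{b_y\ge1/2\}$ therefore has diameter at most $C_\eps\sqrt\tau$. Since $Y$ is normal, $y$ has arbitrarily small neighbourhoods that meet $U$ in a connected set. This proves the last assertion.
\end{proof}

We record two further consequences. Let $d_t$ be the distance of $g(t)$, and let $\varrho_k$ be the path pseudodistance of $\theta_k$ on $U$. Cut a path into pieces of $\theta_k$-length $c\sqrt\tau$. For $t$ as in the last proof, we obtain
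\begin{equation}\label{eq:coarse}
C^{-1}\varrho_k\le d_t\le C_\eps(\varrho_k+\sqrt\tau).
\end{equation}
Also, Propositions~\ref{prop:scal} and~\ref{prop:logsob} and the standard argument of \cite{Dav}, applied to the Dirichlet heat flows, give
\begin{equation}\label{eq:ultra}
\|P_{s,t}h\|_{L^\infty}\le C(t-s)^{-n}\|h\|_{L^1(dV_s)}\qquad(0<s<t\le2s).
\end{equation}

\section{The Limit Flow}\label{sec:limit}

Fix $x$, $\tau_i$ and $Z$ as in Theorem~\ref{thm:main}, and let $\Phi_i$ be the embeddings of Theorem~\ref{thm:known}. From now on, objects of the rescaled flows carry an index $i$. The symbols $\omega(t)$, $dV_t$ and $W$ refer to the limit.

\begin{prop}\label{prop:birat}
The morphism $\pi_0:Z\to Y_0$ is birational.
\end{prop}

\begin{proof}
On $U$ put
\[
u_i=\int_{-1}^1\log\frac{dV_{i,r}}{dV_{i,-1}}\,dr .
\]
Lemma~\ref{lem:Rlower} gives $2\log(dV_{i,1}/dV_{i,-1})-o(1)\le u_i\le o(1)$. Since $\omega_i(1)>0$,
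\[
dd^cu_i\ge2\Ric(\omega_i(-1))-\omega_i(-1).
\]
As $u_i$ is bounded above, it extends to $X$ with the same inequality.

By Theorem~\ref{thm:typeI} and \eqref{eq:coarse}, a $g_i(-1)$-ball about $x$ of fixed large radius has $dV_{i,1}$-volume at least $\kappa$. We have $dV_{i,1}\le2\,dV_{i,-1}$, and the convergence at time $-1$ is measured. So half of this volume lies in the image of a fixed compact subset of $\cR$. Hence $u_i\circ\Phi_i$ does not tend to $-\infty$ locally uniformly.

A subsequence therefore converges in $L^1_{\rm loc}(\cR)$ to a function $u\le0$ with $dd^c(u+2f)\ge\omega(-1)$. The function $u+2f$ extends to a plurisubharmonic function on the normal variety $Z$. It is constant on the compact connected fibres of $\pi_0$, and strictly plurisubharmonic on $\cR$. So the general fibre is a point.
\end{proof}

\begin{prop}\label{prop:smooth}
Each compact subset of $Z^\circ$ is mapped into $U$ by $\Phi_i$ for large $i$. A subsequence of $\Phi_i^*\omega_i(t)$ converges locally smoothly on $Z^\circ\times\R$. The limit satisfies $R\ge0$ and $|t|R\le C$.
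\end{prop}

\begin{proof}
Fix $A\ge2$ and choose multiples $k_i$ of $k_0$ with $k_i\tau_i\to1/A$. As in Proposition~\ref{prop:C0}, the bundles $k_iL$ subconverge on $\cR$ to $(\Lambda,e^{-W_{-A}/A})$ for a flat unitary bundle $\Lambda$.

We first show that $\Lambda$ is trivial. By Lemma~\ref{lem:sections} and Proposition~\ref{prop:C0}, near each point of $Z$ it has a holomorphic section over $\cR$ whose norm is bounded above and below. The logarithm of this norm is a bounded pluriharmonic function. It extends across the singular set, and is locally the real part of a holomorphic function. Thus $\Lambda$ extends to a flat bundle on $Z$. By Takayama \cite{Tak}, a klt Fano fibration induces an isomorphism of fundamental groups. The cone $Y_0$ is contractible, so $\Lambda$ is trivial.

Let $h$ be a regular function on $Y_0$. It has polynomial growth on $Z$, since it is a sum of eigenfunctions of $\xi$ and $\xi(f)=f-R\ge f-C$. We cut $h$ off near infinity and near $Z\setminus\cR$, transplant it, and apply H\"ormander's estimate. This gives holomorphic sections $\sigma_{i,h}$ of $k_iL$ that converge to $h$ on $\cR$ and have bounded rescaled $L^2$ norm.

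On compact subsets of $\cR$, the ratios $\sigma_{i,h}/\sigma_{i,1}$ are uniformly Lipschitz for $\tau_i^{-1}\theta_{k_i}$. This is because $\rho_{k_i}\le C$ and $|\sigma_{i,1}|$ is bounded below. Regular functions give local coordinates at every point of $Z^\circ$. So on a compact set $K\subset Z^\circ$,
\[
\tau_i^{-1}\Phi_i^*\theta_{k_i}\ge c_K\,\Phi_i^*\omega_i(-1).
\]
In particular $\pi$ is an immersion on $\Phi_i(K)$. By Zariski's main theorem, $\Phi_i(K)\subset U$.

Proposition~\ref{prop:cross} now bounds $\omega_i(t)$ from below on $\Phi_i(K)$ for $-1\le t\le c_0A/2$. Lemma~\ref{lem:Rlower} bounds its volume form from above. So the metrics are uniformly equivalent there, and the interior estimates of \cite{ShW} bound all their derivatives. Let $A\to\infty$ and take a diagonal subsequence. The bounds on $R$ follow from Lemma~\ref{lem:Rlower} and the two Type I estimates.
\end{proof}

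\begin{lem}\label{lem:cutoff}
Fix $t_1>0$. There is a function $\varrho\ge0$ on $Z^\circ$ such that $|\nabla\varrho|_{g(t)}\le C$ for $t\in[-1,t_1]$, and $1+\varrho^2$ is comparable to $1+f$.

For each $A$ there are smooth functions $0\le\eta\le1$, exhausting $Z^\circ$, whose supports meet $\{\varrho\le A\}$ in compact sets. They satisfy $\int_{\{\varrho\le A\}}|\nabla\eta|^2\,dV_t\to0$ uniformly for $t\in[0,t_1]$.
\end{lem}

\begin{proof}
Take $k_i$ with $k_i\tau_i$ converging to a small positive constant, and fix $z\in Z^\circ$. Let $\varrho$ be a limit of $\tau_i^{-1/2}\varrho_{k_i}(\Phi_i(z),\Phi_i(\cdot))$. Its properties follow from \eqref{eq:coarse}.

Choose regular functions $h_a$ on $Y_0$ whose common zero set in $Z$ is $Z\setminus Z^\circ$. Scale them so that $\psi_0=\log\sum|h_a|^2\le-1$ on $\{\varrho\le A+1\}$. Let $\zeta$ be a Lipschitz function of $\varrho$ that is supported in this set and equals $1$ on $\{\varrho\le A\}$. Test the inequality $\Delta\psi_0\ge0$ against $\zeta^2(|\psi_0|^{-1}-\delta)_+$ and let $\delta\to0$. This gives
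\[
\int\zeta^2\big|\nabla\log|\psi_0|\big|^2\,dV_t\le4\int|\nabla\zeta|^2\,dV_t\le C .
\]
We take $\eta=\chi(-j^{-1}\log|\psi_0|)$ where $\psi_0\le-1$, and $\eta=1$ elsewhere.
\end{proof}

\section{Self-Similarity and the Main Result}\label{sec:ss}

Extend $W$ to $Z^\circ\times\R$ by $\partial_tW=tR$. Since $\partial_t\Ric=dd^cR$, the first equation in \eqref{eq:ss} continues to hold for all $t$. Thus
\[
\square W=-n,\qquad |\Delta W|\le C,\qquad |W_t-f|\le C(1+|t|).
\]
It remains to prove the second equation. For $t\ge-1$ put
\[
u_t=\int_{-1}^t\log\frac{dV_r}{dV_{-1}}\,dr,\qquad v_t=u_t+(1+t)f,\qquad \mu_t=\xi(v_t)-tf .
\]
The flow equation and the shrinker equation give
\begin{equation}\label{eq:v}
dd^cv_t=\omega(t)+t\,\omega(-1).
\end{equation}
Since $\xi$ is holomorphic, it follows that $\nabla^{1,0}\mu_t=\xi$ and $\Delta\mu_t=\operatorname{div}_t\xi$. At time $-1$ we have $\operatorname{div}\xi=n-R$ and $\xi(f)=f-R$. Hence $\partial_t\mu=\operatorname{div}_t\xi-n$. For $t<0$ this equals $\partial_tW$, and $\mu_{-1}=f$.

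So the complex function $H=\mu-W$ satisfies
\begin{equation}\label{eq:H}
\square H=0,\qquad \nabla^{1,0}H=\xi-\nabla^{1,0}W,\qquad H=0\ \text{ for }-1\le t\le0 .
\end{equation}
We fix $t_1>0$, and take $\varrho$ and $\eta$ from Lemma~\ref{lem:cutoff}.

\begin{lem}\label{lem:L2}
For $t\in[0,t_1]$ and $A\ge1$,
\[
\int_{\{f\le A\}}\big(|H|^2+|\db H|^2\big)\,dV_t\le CA^{n+2}.
\]
\end{lem}

\begin{proof}
The bound holds for $W$ in place of $H$. This follows by integrating $W\Delta W$ against cutoffs. Since $|\db\mu|=|\xi|$, it remains to bound the integrals of $|\xi(v_t)|^2$ and $|\xi|^2_{\omega(t)}$.

Put $a=1/((1+t)A)$ and $G=e^{av_t}$. Since $R\ge0$, the volume form decreases in time. Therefore $u_t\le0$, and
\[
dV_t\le e^{u_t/(1+t)}\,dV_{-1}\le G\,dV_{-1},\qquad G\le e^{f/A}.
\]
By \eqref{eq:v}, $G$ is plurisubharmonic, and
\[
\xi\bar\xi G\ge a^2G\big(|\xi(v_t)|^2+|\xi|^2_{\omega(t)}\big).
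\]
So it suffices to show that $\int_{\{f\le A\}}\xi\bar\xi G\,dV_{-1}\le CA^n$.

Let $\gamma_\lambda$, $\lambda\in\mathbb C$, be the holomorphic flow of $\xi$. It preserves $Z^\circ$. For $|\lambda|\le1$ it changes $1+f$ and $dV_{-1}$ by bounded factors, because $|\xi(f)|\le f$ and $\operatorname{div}_{-1}\xi$ is bounded. If $f(z)\le CA$, then $\lambda\mapsto G(\gamma_\lambda z)$ is subharmonic and uniformly bounded on the unit disc. Hence
\[
\int_{|\lambda|\le1/2}(\xi\bar\xi G)(\gamma_\lambda z)\,d\lambda\le C .
\]
Integrate this over $z\in\{f\le CA\}$ with respect to $dV_{-1}$ and change variables. The required bound follows from Theorem~\ref{thm:known}(3).
\end{proof}

The next lemma uses more than the geometry of $Z^\circ$. For example, on a flat cone of angle greater than $2\pi$, the holomorphic function $1/z$ is square integrable near the vertex, but its gradient is not.

\begin{lem}\label{lem:full}
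For $s\in(0,t_1]$ and $A\ge1$,
\[
\int_{\{\varrho<A\}}|\partial H|^2\,dV_s\le C\int_{\{\varrho\le A+1\}}\big(|H|^2+|\db H|^2\big)\,dV_s .
\]
\end{lem}

\begin{proof}
Let $\zeta$ be a Lipschitz function of $\varrho$, equal to $1$ on $\{\varrho\le A\}$ and supported in $\{\varrho\le A+1\}$. Put $F=\zeta H(s)$. The function $\eta F$ has compact support in $Z^\circ$. Transplant it by $\Phi_i$ to a function $h_i$ on $M$, and put $w_i=P^i_{s,t}h_i$ for $s<t\le2s$.

By Proposition~\ref{prop:grad}, $w_i$ and its gradient are bounded. So Stokes' theorem with the cutoffs $\eta_j$ gives $\|\partial w_i\|_{L^2}=\|\db w_i\|_{L^2}$. Now apply \eqref{eq:grad} to
\[
\db(\eta F)=\eta\,\db F+F\,\db\eta .
\]
The operator $P^i_{s,t}$ has norm $1+o(1)$ on $L^1$ and on $L^2$. By \eqref{eq:ultra}, its norm from $L^1$ to $L^2$ is at most $C(t-s)^{-n/2}$. Therefore
\begin{equation}\label{eq:key}
\limsup_{i\to\infty}\|\partial w_i\|_{L^2}\le\|\db F\|_{L^2}+C(t-s)^{-n/2}\|F\|_{L^2}\|\nabla\eta\|_{L^2(\{\varrho\le A+1\})}.
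\end{equation}

Let $K\subset\{\varrho<A\}$ be compact, and suppose that $\eta=1$ on a fixed neighbourhood of $K$. There the initial value of $w_i\circ\Phi_i$ is the smooth function $H(s)$. Also $\|w_i\|_{L^2}\le2\|F\|_{L^2}$. Interior estimates up to the initial time give
\[
\|w_i\circ\Phi_i-H(s)\|_{C^1(K)}\le C_K(t-s)
\]
for large $i$, with $C_K$ independent of $\eta$. In \eqref{eq:key} we first let $\eta\to1$ and then $t\downarrow s$. This gives $\|\partial H\|_{L^2(K)}\le\|\db F\|_{L^2}$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{prop:H}
We have $H=0$ for all $t\ge0$.
\end{prop}

\begin{proof}
Let $h$ be the real or imaginary part of $H$. By Lemmas~\ref{lem:L2} and~\ref{lem:full}, $\int(h^2+|\nabla h|^2)e^{-\varrho}\,dV_t$ is bounded for $t\in[0,t_1]$.

Let $\Gamma$ be the convex $C^1$ function that equals $y^2$ for $|y|\le N$ and is affine outside this interval. Put $\phi=\eta\zeta e^{-\varrho}$, with $\zeta$ as in the last proof. Since $R\ge0$ and $h(0)=0$,
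\[
\int\Gamma(h)\phi\,dV_t\le-\int_0^t\!\!\int\Big(\Gamma''(h)|\nabla h|^2\phi+\Gamma'(h)\langle\nabla h,\nabla\phi\rangle\Big)\,dV_r\,dr .
\]
As $\Gamma'$ is bounded and $\nabla h$ is square integrable, the term containing $\nabla\eta$ disappears when $\eta\to1$. Next let $A\to\infty$ and $N\to\infty$. Using $|\nabla\varrho|\le C$ and Cauchy--Schwarz, we obtain
\[
\int h^2e^{-\varrho}\,dV_t\le C\int_0^t\!\!\int h^2e^{-\varrho}\,dV_r\,dr .
\]
Gronwall's lemma gives $h=0$ on $[0,t_1]$, and $t_1$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Birationality is Proposition~\ref{prop:birat}. Part (1) and the scalar curvature bounds are Proposition~\ref{prop:smooth}. Part (2) follows from \eqref{eq:H} and Proposition~\ref{prop:H}.

We prove (3). Let $d_t$ now denote the intrinsic distance of $(Z^\circ,g(t))$. Fix $t>0$ and $z,z'\in Z^\circ$. Smooth convergence gives
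\[
\limsup_{i\to\infty} d_{i,t}(\Phi_i(z),\Phi_i(z'))\le d_t(z,z').
\]

For the reverse inequality take $s\in[t/2,t)$, and put $F=(A-d_s(z,\cdot))_+$ with $A$ large. The function $\varrho$ is bounded on the support of $F$. Transplant $\eta F$ to a function $h_i$ on $M$. By \eqref{eq:grad} and \eqref{eq:ultra},
\[
|\nabla P^i_{s,t}h_i|\le1+o(1)+C(t-s)^{-n}\|F\nabla\eta\|_{L^1}\qquad\text{on }M .
\]
Local barriers show that, at the images of $z$ and $z'$, the function $P^i_{s,t}h_i$ differs from $F$ by at most $C\sqrt{t-s}$. This bound is independent of $i$ and $\eta$. Letting $i\to\infty$ and then $\eta\to1$, we obtain
\[
\liminf_{i\to\infty} d_{i,t}(\Phi_i(z),\Phi_i(z'))\ge d_s(z,z')-C\sqrt{t-s}.
\]
By self-similarity, $d_s(z,z')\to d_t(z,z')$ as $s\uparrow t$. So the distances converge, locally uniformly on $Z^\circ\times Z^\circ$.

It remains to show that the images of compact sets are almost dense. By \eqref{eq:coarse}, the part in $U$ of a $g_i(t)$-ball of radius $A+1$ about $\Phi_i(z)$ lies in a $g_i(-1)$-ball of bounded radius. Recall that $dV_{i,t}\le2\,dV_{i,-1}$ and that the convergence at time $-1$ is measured. So for small $\eps>0$ there is a compact set $K\subset Z^\circ$ with the following property. For large $i$, the complement of $\Phi_i(K)$ in this ball has $dV_{i,t}$-volume less than $\kappa\eps^{2n}$. By Theorem~\ref{thm:typeI}, every point of the ball of radius $A$ is then within distance $\eps$ of $\Phi_i(K)$. This proves (3).

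Finally, $W_0\circ D_\lambda=\lambda W_0$. By self-similarity and dominated convergence, for every $t$,
\[
A^{-n}\Vol_{\omega(t)}\{W_0\le A\}=\Vol_{\omega(t/A)}\{W_0\le1\}\longrightarrow\Vol_{\omega(0)}\{W_0\le1\}\in(0,\infty)
\]
as $A\to\infty$. For $t\ne0$, \eqref{eq:coarse} and Theorem~\ref{thm:known}(3) show that $1+W_0$ is comparable to $1+d_t(z,\cdot)^2$. Hence both solitons have Euclidean volume growth.
\end{proof}

\end{document}
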